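\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newcommand{\vp}{\varphi}
\newcommand{\m}[1]{\mathbb{#1}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathbf{\Lambda}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\QS}{\operatorname{QS}}
\newcommand{\WP}{\operatorname{WP}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\title{On the extremal dilatation of a welding homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
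Let $K(\vp)$ be the least dilatation of a quasiconformal extension of a circle homeomorphism $\vp$, and let $\CC_\vp$ be its composition operator on $\dot H^{1/2}$. The Grunsky inequalities for quasicircles and Ahlfors' bound for Fredholm eigenvalues both say that $\|\CC_\vp\|^2\le K(\vp)$. In the opposite direction, only exponential bounds appear to be known. We prove that
\[
K(\vp)\le 8\,\|\CC_\vp\|^2 .
\]
Thus the universal period mapping preserves Teichm\"uller distances up to the additive constant $\frac12\log 8$.

The method gives three further results. If $\vp$ distorts moduli of quadrilaterals by at most $Q$, then $K(\vp)\le CQ\log(eQ)$, and the logarithm is necessary. In terms of the Loewner energy, $K(\vp)\le C(1+I^L(\vp))^2$, and the exponent is optimal. Finally, a pseudo-Anosov map translates the universal Teichm\"uller space at exactly half the speed at which it translates the Teichm\"uller space of its surface.
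\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\gamma$ be a quasicircle, and let $f:\m D\to D$ and $g:\m D^*\to D^*$ be conformal maps from the two sides of the unit circle $\m S^1$ onto the two sides of $\gamma$. The welding $\vp=g^{-1}\circ f|_{\m S^1}$ belongs to the group $\QS(\m S^1)$ of orientation-preserving quasisymmetric homeomorphisms, and every element of this group arises in this way. Its \emph{extremal dilatation} is
\[
K(\vp)=\min\{K:\ \vp \text{ has a $K$-quasiconformal extension to } \m D\}.
\]
This is also the least dilatation of a quasiconformal extension of $f$ or of $g$ to the sphere, and of a quasiconformal reflection in $\gamma$. It defines the Teichm\"uller distance $d_T([\vp_1],[\vp_2])=\frac12\log K(\vp_1\circ\vp_2^{-1})$ on the universal Teichm\"uller space $T(1)=\text{M\"ob}(\m S^1)\backslash\QS(\m S^1)$.

Computing $K(\vp)$ is a nonlinear extremal problem, and it is an old question how much of it can be read from linear data. Let $\CC_\vp u=u\circ\vp$ act on $\dot H^{1/2}$, the boundary values of functions of finite Dirichlet integral modulo constants. Quasi-invariance of the Dirichlet integral gives
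\begin{equation}\label{eq:classical}
\|\CC_\vp\|^2\le K(\vp),
\end{equation}
see \cite{BA}. This inequality has several classical forms. If $\kappa$ is the norm of the Grunsky operator of $g$, then $\|\CC_\vp\|^2=(1+\kappa)/(1-\kappa)$, and \eqref{eq:classical} is K\"uhnau's strengthening of the Grunsky inequalities \cite{Ku71}. The number $1/\kappa$ is the least nontrivial positive Fredholm eigenvalue of $\gamma$ \cite{Sch,Ku82}, and in these terms \eqref{eq:classical} is Ahlfors' inequality \cite{Ahl}.

Recently, Fan, Viklund and Wang \cite{FVW} introduced an operator $\OO_\vp$ built from the Fourier coefficients of $\log|(\vp(z)-\vp(w))/(z-w)|$. They proved that $2\OO_\vp=\mathbf I-\CC_\vp\CC_\vp^*$ and expressed the Loewner energy $I^L(\vp)$ as a determinant involving $\OO_\vp$. Here \eqref{eq:classical} becomes their Grunsky inequality $\|\OO_\vp\|\le\frac12(K(\vp)-1)$. So the K\"ahler potential of the Weil--Petersson metric can be read from $\OO_\vp$, and one may ask whether the Teichm\"uller distance can be read from it too.

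Qualitatively, \eqref{eq:classical} has a converse. Boundedness of $\CC_\vp$ implies quasisymmetry \cite{BA,NS}, and a univalent function with $\kappa<1$ extends quasiconformally \cite[Section~9.4]{Pom}. Equality can fail in \eqref{eq:classical}, see \cite{Ku86}. To our knowledge, the quantitative converses available for large distortion go through the quasisymmetry constant and an extension operator. They have the form
\[
K(\vp)\le \exp\bigl(C\|\CC_\vp\|^2\bigr);
\]
see \cite{BA,Ku82} and the survey \cite{Kru}. The aim of this paper is to close this exponential gap.

\subsection{Main results}
Unless stated otherwise, $c$ and $C$ denote positive absolute constants, and $a\asymp b$ means $ca\le b\le Ca$.

\subsection*{A converse to the Grunsky inequalities}

\begin{thm}\label{thm:main}
For every $\vp\in\QS(\m S^1)$,
\[
\|\CC_\vp\|^2\le K(\vp)\le 8\,\|\CC_\vp\|^2 .
\]
Equivalently, $1+2\|\OO_\vp\|\le K(\vp)\le 8\,(1+2\|\OO_\vp\|)$.
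\end{thm}

In the language of univalent functions, this reads as follows.

\begin{corollary}\label{cor:grunsky}
Let $g$ be univalent in $\m D^*$ with $g(\infty)=\infty$, and suppose that its Grunsky operator has norm $\kappa<1$. Let $k$ be the least $L^\infty$-norm of the Beltrami coefficient of a quasiconformal extension of $g$. Then
\[
\tfrac18(1-\kappa)\le 1-k\le 1-\kappa .
\]
The curve $g(\m S^1)$ admits a quasiconformal reflection of dilatation at most $8(1+\kappa)/(1-\kappa)$.
\end{corollary}

The universal period mapping sends $[\vp]\in T(1)$ to the Grunsky operator of $f$. It is a holomorphic and equivariant map into the Siegel disk of symmetric operators of norm less than one \cite{NS,TT}. The Kobayashi distance of this disk pulls back to
\[
d_S([\vp_1],[\vp_2])=\log\|\CC_{\vp_1\circ\vp_2^{-1}}\|.
\]
Let $d_C$ be the Carath\'eodory distance on $T(1)$.

\begin{corollary}\label{cor:period}
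On $T(1)$ we have $d_T-\frac12\log 8\le d_S\le d_C\le d_T$.
\end{corollary}

There is no such statement for the period mapping of closed surfaces of genus at least two, which is constant on the unbounded orbits of the Torelli group. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sect:combs}.

\subsection*{Condensers and quadrilaterals}
For disjoint closed sets $A,B\subset\m S^1$, let $m(A,B)$ be the capacity of the condenser $(A,B)$ in $\m D$, that is, the reciprocal of their extremal distance. Consider the inequalities
\begin{equation}\label{eq:PQ}
m(\psi(A),\psi(B))\le M\, m(A,B),\qquad \psi\in\{\vp,\vp^{-1}\}.
\end{equation}
Let $Q(\vp)$ be the least $M$ for which they hold whenever $A$ and $B$ are arcs. Let $P(\vp)$ be the least $M$ for which they hold whenever $A$ is an arc and $B$ is arbitrary. Then $Q(\vp)\le P(\vp)\le\|\CC_\vp\|^2\le K(\vp)$.

The number $Q(\vp)$ is the maximal distortion of quadrilaterals, the boundary version of the geometric definition of quasiconformality. Anderson and Hinkkanen \cite{AH} showed that it can be smaller than $K(\vp)$; see also \cite{Str99,Ku00}. We determine how much smaller.

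\begin{thm}\label{thm:quad}
For every $\vp\in\QS(\m S^1)$,
\[
K(\vp)\le 128\,P(\vp)\qquad\text{and}\qquad K(\vp)\le C\,Q(\vp)\log\bigl(eQ(\vp)\bigr).
\]
There are $\vp$ with $Q(\vp)$ arbitrarily large and $K(\vp)\ge c\,Q(\vp)\log Q(\vp)$.
\end{thm}

\subsection*{Loewner energy}
Let $\WP(\m S^1)$ be the Weil--Petersson class, which consists of the weldings of finite Loewner energy. It is known that $K(\vp)$ is bounded in terms of $I^L(\vp)$, see \cite{RW}. We obtain the optimal order of growth.

\begin{thm}\label{thm:energy}
If $\vp\in\WP(\m S^1)$, then
\[
K(\vp)\le C\,\bigl(1+I^L(\vp)\bigr)^2 .
\]
There are smooth curves of arbitrarily large energy for which $K(\vp)\ge c\,I^L(\vp)^2$.
\end{thm}

\subsection*{Growth under iteration}
Let $T$ be a pseudo-Anosov homeomorphism of a closed hyperbolic surface $S$, with stretch factor $\lambda>1$. Let $\vp$ be the boundary map of a lift of $T$ to $\m D$. An extension of the iterate $\vp^{\circ n}$ that descends to $S$ has dilatation at least $\lambda^{2n}$, and this growth rate is attained \cite[Chapter~14]{FM}. McMullen \cite{McM} proved that lifts of Teichm\"uller maps between closed surfaces are never extremal in $\m D$. The next theorem shows that asymptotically one gains a square root.

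\begin{thm}\label{thm:pA}
There are $c,C>0$, depending on $S$ and $T$, such that for all $n\ge1$,
\[
c\lambda^n\le \|\CC_\vp^n\|^2\le K(\vp^{\circ n})\le Cn\lambda^n .
\]
In particular, $\CC_\vp$ has spectral radius $\sqrt\lambda$, and $\frac1n d_T([\mathrm{id}],[\vp^{\circ n}])\to\frac12\log\lambda$.
\end{thm}

It follows that no conformally natural extension operator has dilatation $O(K(\vp)^{\alpha})$ with $\alpha<2$, since such an extension of $\vp^{\circ n}$ descends to $S$. Theorems~\ref{thm:quad}, \ref{thm:energy} and \ref{thm:pA} are proved in Sections~\ref{sect:quad}, \ref{sect:energy} and \ref{sect:pA}.

\subsection{Discussion}
We do not construct extensions. As in Strebel's work \cite{Str99}, we approximate $K(\vp)$ by the dilatation of a Teichm\"uller map between polygons. This dilatation is detected by a pair of measured foliations, as in Kerckhoff's formula \cite{Ker}. The operator $\CC_\vp$ only sees foliations that come from functions, and a quadratic differential with zeros of odd order does not give such foliations. The main step is to cover the flat polygon, with bounded overlap, by pieces on which both foliations can be oriented. We call these pieces combs.

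The combs come from a breadth-first search in the crossing graph of the trajectories. Gy\'arf\'as \cite{Gy} used such a layering to color intersection graphs of chords, and the window partition of computational geometry \cite{Suri} is closely related. We have not seen it used in Teichm\"uller theory. The example in Theorem~\ref{thm:quad} was suggested by the fact that Carleson measures for the Dirichlet space cannot be tested on single arcs \cite{Ste}.

We do not know the best constant in Theorem~\ref{thm:main}; by \cite{Ku86} it is larger than $1$. Nor do we know whether the factor $n$ in Theorem~\ref{thm:pA} is needed.

\section{Preliminaries}

\subsection{Operator norms}
For a real function $u$ on a domain, let $\cD(u)=\int|\nabla u|^2$. For $u$ on $\m S^1$, the same symbol denotes the Dirichlet integral of the harmonic extension, which is minimal among all extensions. It is a constant multiple of $\|u\|^2_{\dot H^{1/2}}$. The following identities are known, and we recall how they follow from \cite{TT,FVW}.

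\begin{lemma}\label{lem:norms}
Let $\vp\in\QS(\m S^1)$. The Grunsky operators of $f$ and $g$ have the same norm $\kappa$, and
\[
\|\CC_{\vp^{-1}}\|^2=\|\CC_\vp\|^2=1+2\|\OO_\vp\|=\frac{1+\kappa}{1-\kappa}.
\]
\end{lemma}

\begin{proof}
With respect to positive and negative Fourier modes,
\[
\CC_\vp=\begin{pmatrix}X&Y\\ \overline Y&\overline X\end{pmatrix},\qquad
\CC_\vp^{-1}=\mathbf J\CC_\vp^*\mathbf J^{-1},\qquad XX^*=I+YY^*,
\]
where $\mathbf J$ is the Hilbert transform \cite[Sections~3.1 and 4.3]{FVW}. Hence $\CC_\vp$ and its inverse have the same norm $e^r$, and $2\|\OO_\vp\|=e^{2r}-1$.

The average of $\CC_\vp\CC_\vp^*$ and its inverse is block diagonal, with blocks $I+2YY^*$ and its conjugate. So $\|Y\|=\sinh r$ and $\|X\|=\cosh r$. By \cite[Lemma~2.6 and Theorem~3.5]{FVW}, the Grunsky operators $B_1$ of $f$ and $B_4$ of $g$ satisfy $B_1B_1^*=I-(XX^*)^{-1}$ and $B_4^*B_4=I-(X^*X)^{-1}$. Both therefore have norm $\tanh r$.
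\end{proof}

\subsection{Capacity and Green energy}
For a closed set $A\subset\m S^1$, let $H_A$ be the space of continuous real functions $v$ on $\m S^1$ with $\cD(v)<\infty$ and $v|_A=0$. Then
\[
m(A,B)=\inf\{\cD(v):v\in H_A,\ v|_B\ge1\}.
\]
This quantity is symmetric, monotone and subadditive in each argument. If $A,B$ are arcs and $A',B'$ are the two complementary arcs, then
\begin{equation}\label{eq:conj}
m(A,B)\,m(A',B')=1 .
\end{equation}
So in the definition of $Q(\vp)$ it is enough to use one of the two maps $\vp^{\pm1}$.

Let $A$ and $B$ have endpoints $a_1,a_2$ and $b_1,b_2$, in this cyclic order. The classical asymptotics of the modulus of a quadrilateral give
\begin{equation}\label{eq:cr}
m(A,B)\asymp\vartheta(\log\chi),\qquad \chi=\frac{|a_1-a_2|\,|b_1-b_2|}{|a_2-b_1|\,|b_2-a_1|},
\end{equation}
where $\vartheta(t)=1+t$ for $t\ge0$ and $\vartheta(t)=1/(1-t)$ for $t\le0$. Note that $\vartheta$ is increasing and $\vartheta(t+O(1))\asymp\vartheta(t)$.

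\begin{definition}
For a closed arc $I$ and a finite positive measure $\nu$ on $\m S^1\smallsetminus I$, set
\[
\cE_I(\nu)=\sup\Bigl\{\Bigl(\int v\,\dd\nu\Bigr)^2: v\in H_I,\ \cD(v)\le1\Bigr\}.
\]
Let $G(\vp)$ be the least constant such that $\cE_{\psi(I)}(\psi_*\nu)\le G(\vp)\,\cE_I(\nu)$ for all $I$, all $\nu$ and $\psi\in\{\vp,\vp^{-1}\}$.
\end{definition}

By the definition, Lemma~\ref{lem:norms} and \eqref{eq:classical},
\begin{equation}\label{eq:GC}
G(\vp)\le\|\CC_\vp\|^2\le K(\vp).
\end{equation}

We will often use the \emph{strip model}. Map $\m D$ conformally onto $\Sigma=\m R\times(0,\pi/2)$ so that $I$ becomes the lower edge, and identify the upper edge with $\m R$. After reflection in the upper edge, $\cE_I$ is twice the Green energy in a strip of width $\pi$ of a measure on its midline. Thus
\begin{equation}\label{eq:green}
\cE_I(\nu)=\frac1\pi\iint\Phi(|x-y|)\,\dd\nu(x)\,\dd\nu(y),\qquad \Phi(L)=\log\coth\frac L2 .
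\end{equation}
Let $m(L)$ be the capacity between the lower edge and an interval of length $L$ on the upper edge. Here $\chi=e^{2L}-1$, so \eqref{eq:cr} gives
\begin{equation}\label{eq:mL}
\begin{gathered}
m(L)\asymp 1/\Phi(L)\ \text{ for } L\le1,\qquad m(L)\asymp L\ \text{ for } L\ge1,\\
\Phi(L)\le C\,m(L)^{-1}e^{-c\,m(L)}\ \text{ for all } L>0.
\end{gathered}
\end{equation}

\subsection{Extremal maps of polygons}\label{sect:polygons}
Let $V\subset\m S^1$ be a finite set of at least four points, called \emph{vertices}. The components of $\m S^1\smallsetminus V$ are the \emph{sides}. Let $K_V$ be the least dilatation of a quasiconformal self-map of $\m D$ that agrees with $\vp$ on $V$. If $V$ increases to a dense set, then a subsequence of the extremal maps converges to an extension of $\vp$. Hence
\begin{equation}\label{eq:KV}
K(\vp)=\sup_V K_V .
\end{equation}
We use the following classical description, which comes from Teichm\"uller's theorem on the sphere punctured at $V$.

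\begin{thm}[See \cite{Str99,Str84}]\label{thm:teich}
Suppose $K_V>1$, and let $F$ be the extremal map. There are nonzero quadratic differentials $q$ and $\tilde q$ with the following properties.
\begin{enumerate}
\item They are holomorphic on $\overline{\m D}$, except for at most simple poles on $V$ and $\vp(V)$ respectively, and they are real along $\m S^1$.
\item In their natural coordinates, $F$ is the map $\xi+\ii\eta\mapsto K_V^{1/2}\xi+\ii K_V^{-1/2}\eta$.
\item After removing finitely many horizontal trajectories of $q$, the disk is a finite disjoint union of open Euclidean rectangles for the metric $|q|$. Each rectangle is swept out by horizontal trajectories that join one side to a second side and meet $\m S^1$ orthogonally at regular points. The same holds for vertical trajectories.
\end{enumerate}
\end{thm}

We call these rectangles horizontal and vertical \emph{bands}, and the trajectories in them \emph{leaves}. Each band $a$ has two \emph{end sides}, which contain the endpoints of its leaves. We write $w_a$ for its width, measured across the leaves, and $|\cdot|$ for area in the metric $|q|$. Note that $F$ preserves area, and that $F$ and $\vp$ map each side onto the same arc.

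\section{The comb decomposition}\label{sect:combs}
In this section we fix $V$ with $K_V>1$ and use the notation of Section~\ref{sect:polygons}.

\subsection{Crossing bands}

\begin{lemma}\label{lem:cross}
A horizontal leaf and a vertical leaf meet at most once. They meet if and only if their endpoints alternate on $\m S^1$ and each of the four arcs between these endpoints contains a vertex.
\end{lemma}

\begin{proof}
Consider a Jordan subdomain of $\m D$ bounded by finitely many horizontal and vertical arcs. Its interior angles $\theta_j$ in the metric $|q|$ are positive multiples of $\pi/2$. By the Gauss--Bonnet formula,
\[
\sum_j(\pi-\theta_j)=2\pi+\pi Z,
\]
where $Z\ge0$ counts the zeros of $q$ inside. So at least four of the angles equal $\pi/2$.

Two leaves that meet twice would bound a domain with only two corners, which is impossible. If they meet once, they cross and cut $\m D$ into four domains. Each of these has three right angles on the leaves, and so it has a fourth one in the interior of its arc on $\m S^1$. The angle of $\m D$ at a boundary point where $q$ has order $j$ is $(j+2)\pi/2$. Thus the fourth right angle is at a simple pole, which is a vertex. Conversely, two cross-cuts with alternating endpoints must meet.
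\end{proof}

The condition in the lemma depends only on the end sides. Therefore a horizontal band $a$ and a vertical band $b$ are either disjoint, or every leaf of $a$ meets every leaf of $b$ exactly once. In the second case we say that they \emph{cross} and write $a\sim b$; then $|a\cap b|=w_aw_b$. Summing over unordered crossing pairs, and over the bands of both directions, we get
\begin{equation}\label{eq:areas}
\sum_{a\sim b}|a\cap b|=|\m D|,\qquad \sum_a|a|=2|\m D| .
\end{equation}

\subsection{Combs}

\begin{definition}
A \emph{comb} is a triple $(I,\cR,\cW)$, where $I$ is a closed arc between two vertices and $\cR,\cW$ are nonempty sets of bands, such that:
\begin{itemize}
\item one of $\cR,\cW$ consists of horizontal bands and the other of vertical bands;
\item every band in $\cR$ has exactly one end side in $I$;
\item no band in $\cW$ has an end side in $I$.
\end{itemize}
We also write $\cR$ and $\cW$ for the unions of these bands.
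\end{definition}

\begin{lemma}\label{lem:comb}
There is a comb with $|\cR\cap\cW|^2\ge\frac18|\cR|\,|\cW|$.
\end{lemma}

\begin{proof}
We construct a finite family of combs $(I_j,\cR_j,\cW_j)$ with three properties.
\begin{enumerate}
\item[(a)] For each crossing pair, there is a $j$ such that one band is in $\cR_j$ and the other is in $\cW_j$.
\item[(b)] Each band belongs to at most two of the $\cR_j$.
\item[(c)] Each band belongs to at most one of the $\cW_j$.
\end{enumerate}
This is enough. Indeed, let $\theta$ be the largest of the ratios $|\cR_j\cap\cW_j|/(|\cR_j||\cW_j|)^{1/2}$. By \eqref{eq:areas} and the Cauchy--Schwarz inequality,
\[
|\m D|\le\sum_j|\cR_j\cap\cW_j|\le\theta\Bigl(\sum_j|\cR_j|\Bigr)^{1/2}\Bigl(\sum_j|\cW_j|\Bigr)^{1/2}
\le\theta\,(4|\m D|)^{1/2}(2|\m D|)^{1/2},
\]
so $\theta^2\ge1/8$.

Choose one leaf in each band and call it, together with its endpoints, the \emph{core} of the band. Two distinct cores meet exactly when their bands cross. The relation $\sim$ makes the set of bands into a bipartite graph, and we treat each connected component separately. Fix a band $a_0$ in the component, and let $\mathcal L_k$ be the set of bands at graph distance $k$ from $a_0$. All bands in $\mathcal L_k$ have the same direction, and each crossing is between two consecutive layers.

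For the crossings between $\mathcal L_0$ and $\mathcal L_1$, take $\cR=\{a_0\}$ and $\cW=\mathcal L_1$, and let $I$ be the closure of one end side of $a_0$. This is a comb by Lemma~\ref{lem:cross}.

Now let $k\ge1$. The union $\Gamma$ of the cores of the bands in $\mathcal L_0\cup\dots\cup\mathcal L_{k-1}$ is connected. Call the components of $\m S^1\smallsetminus\Gamma$ \emph{gaps}. For a gap $J$, set
\begin{align*}
\cR_J&=\{b\in\mathcal L_k:\text{ the core of $b$ has an endpoint in } J\},\\
\cW_J&=\{a\in\mathcal L_{k+1}:\text{ the core of $a$ has both endpoints in } J\}.
\end{align*}
We keep only the gaps with $\cW_J\ne\emptyset$. Properties (b) and (c) are immediate.

If $a\in\mathcal L_{k+1}$, then its core is disjoint from $\Gamma$, so $\Gamma$ lies on one side of it. Hence one of the two closed arcs of $\m S^1$ bounded by its endpoints lies in a gap $J$, and $a\in\cW_J$. If $b\in\mathcal L_k$ crosses $a$, then the core of $b$ has an endpoint on that arc, so $b\in\cR_J$. This proves (a). It also shows that $\cR_J\ne\emptyset$.

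It remains to find the arc. The sides that do not meet $\overline J$ are consecutive; let $I_J$ be the closure of their union. No band of $\cW_J$ has an end side in $I_J$. Let $b\in\cR_J$, and let its core have endpoints $x\in J$ and $y$. This core crosses some core $\ell\subset\Gamma$. The endpoints of $\ell$ divide $\m S^1$ into two open arcs. One of them contains $J$, and the other contains $y$. By Lemma~\ref{lem:cross}, the second arc contains a vertex between $y$ and each endpoint of $\ell$. So the side containing $y$ lies in $I_J$, while the side containing $x$ does not. Thus $(I_J,\cR_J,\cW_J)$ is a comb.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
A comb gives a test function and a test measure. The maps $F$ and $\vp$ may differ inside the sides, but this does no harm because both test objects are positive.

\begin{proposition}\label{prop:key}
For every $\vp\in\QS(\m S^1)$, we have $K(\vp)\le 8\,G(\vp)$.
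\end{proposition}

\begin{proof}
Since $G(\vp)\ge1$, by \eqref{eq:KV} it suffices to show that $K_V\le8G(\vp)$ when $K_V>1$. Take the comb from Lemma~\ref{lem:comb}. We may assume that $\cR$ is vertical and $\cW$ is horizontal. Otherwise we replace $(\vp,F,q,\tilde q)$ by $(\vp^{-1},F^{-1},-\tilde q,-q)$ and the comb by its image under $F$. This exchanges the two directions and preserves $K_V$, $G(\vp)$ and all areas.

\emph{The function.} A band $a\in\cW$ separates the closed disk into two parts. Since $a$ has no end side in $I$, one of these parts contains $I$. Let $u_a$ be the continuous function which is $0$ on that part, is $w_a$ on the other part, and is a linear function of $\eta$ on $a$. Set $u=\sum_{a\in\cW}u_a$. The bands in $\cW$ are disjoint, so the boundary values of $u$ satisfy
\[
u\in H_I,\qquad \cD(u)\le|\cW| .
\]
For $b\in\cR$, let $\sigma_b$ be the end side of $b$ outside $I$. If $a\in\cW$ crosses $b$, then by Lemma~\ref{lem:cross} every leaf of $a$ separates the two end sides of $b$. So $u_a=w_a$ on $\sigma_b$. As all $u_a$ are nonnegative,
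\begin{equation}\label{eq:ulower}
u\ge\sum_{a\in\cW,\ a\sim b}w_a\qquad\text{on the whole side }\sigma_b .
\end{equation}

\emph{The measure.} For each leaf $\ell$ of a band $b\in\cR$, the curve $F(\ell)$ joins $\vp(I)$ to a point $e(\ell)\in\vp(\sigma_b)$. Give the leaves of $\cR$ the transverse measure $|\dd\xi|$, and let $\nu$ be its image under $e$. If $v\in H_{\vp(I)}$ is extended harmonically, then
\[
|v(e(\ell))|\le\int_{F(\ell)}|\nabla v|\,\dd s,
\]
where we use the metric $|\tilde q|$. We integrate over the leaves. Since $F$ multiplies the widths of vertical bands by $K_V^{1/2}$ and preserves area,
\[
\int|v|\,\dd\nu\le K_V^{-1/2}\int_{F(\cR)}|\nabla v|\le K_V^{-1/2}\,|\cR|^{1/2}\,\cD(v)^{1/2}.
\]
Thus $\cE_{\vp(I)}(\nu)\le|\cR|/K_V$.

\emph{The pairing.} The part of $(\vp^{-1})_*\nu$ that comes from $b$ has mass $w_b$ and lies on $\sigma_b$. By \eqref{eq:ulower},
\[
\int u\,\dd(\vp^{-1})_*\nu\ge\sum_{b\in\cR}\ \sum_{a\in\cW,\ a\sim b}w_aw_b=|\cR\cap\cW| .
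\]
Therefore
\[
\frac{|\cR|}{8}\le\frac{|\cR\cap\cW|^2}{|\cW|}\le\cE_I\bigl((\vp^{-1})_*\nu\bigr)\le G(\vp)\,\cE_{\vp(I)}(\nu)\le G(\vp)\frac{|\cR|}{K_V},
\]
which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Proposition~\ref{prop:key}, \eqref{eq:GC} and Lemma~\ref{lem:norms}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:grunsky}]
By \cite[Section~9.4]{Pom}, $g(\m S^1)$ is a quasicircle. Its welding satisfies $K(\vp)=(1+k)/(1-k)$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:norms}, this number lies between $(1+\kappa)/(1-\kappa)$ and $8(1+\kappa)/(1-\kappa)$. Hence $k\ge\kappa$, and
\[
1-k=\frac{2}{1+K(\vp)}\ge\frac{2(1-\kappa)}{9+7\kappa}\ge\frac{1-\kappa}{8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:period}]
The first inequality is Theorem~\ref{thm:main}. The other two are standard. All three distances are invariant under right translations, so we may assume that one point is $[\mathrm{id}]$. The matrix coefficients of the period mapping against unit vectors are holomorphic maps $T(1)\to\m D$ that vanish there. This gives $d_C\ge\operatorname{artanh}\kappa=d_S$. The Schwarz lemma on disks of Beltrami coefficients gives $d_C\le d_T$.
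\end{proof}

\section{Condensers and quadrilaterals}\label{sect:quad}

\subsection{Upper bounds}
By Proposition~\ref{prop:key}, it is enough to bound $G(\vp)$. The first bound uses the dyadic truncation behind Maz'ya's capacitary inequality.

\begin{lemma}\label{lem:P}
We have $G(\vp)\le16P(\vp)$.
\end{lemma}

\begin{proof}
Let $\psi\in\{\vp,\vp^{-1}\}$, and let $u\in H_{\psi(I)}$ satisfy $u\ge0$ and $\cD(u)\le1$. For $j\in\m Z$, put $E_j=\{u\ge2^j\}\subset\m S^1$. Truncating the harmonic extension of $u$ between $2^{j-1}$ and $2^j$ shows that
\[
\sum_j4^{j-1}m(\psi(I),E_j)\le1 .
\]
Given $\varepsilon>0$, we can therefore choose $v_j\in H_I$ with $0\le v_j\le1$, with $v_j=1$ on $\psi^{-1}(E_j)$, and with $\sum_j4^{j+1}\cD(v_j)\le16P(\vp)+\varepsilon$. We take $v_j=0$ when $E_j$ is empty.

The function $v=\sup_j2^{j+1}v_j$ belongs to $H_I$. It satisfies $v\ge u\circ\psi$ and $\cD(v)\le16P(\vp)+\varepsilon$. For a positive measure $\nu$, it follows that
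\[
\Bigl(\int u\,\dd\psi_*\nu\Bigr)^2\le\Bigl(\int v\,\dd\nu\Bigr)^2\le(16P(\vp)+\varepsilon)\,\cE_I(\nu).
\]
Nonnegative $u$ suffice in the definition of $\cE_{\psi(I)}$, since $\cD(|u|)\le\cD(u)$.
\end{proof}

For use in Section~\ref{sect:energy}, we also introduce
\[
\rho(\vp)=\sup\bigl\{m(\psi(A),\psi(B)):\ A,B\text{ arcs},\ m(A,B)\le1,\ \psi\in\{\vp,\vp^{-1}\}\bigr\}.
\]
By \eqref{eq:conj}, $\rho(\vp)\ge1$.

\begin{lemma}\label{lem:Q}
We have $G(\vp)\le CQ(\vp)\log(eQ(\vp))$ and $G(\vp)\le C\rho(\vp)^2$.
\end{lemma}

\begin{proof}
Write $Q=Q(\vp)$ and $\rho=\rho(\vp)$. In the strip models of $I$ and $\psi(I)$, the map $\psi$ induces a homeomorphism $h$ of $\m R$. For $x\ne y$, put $L=|x-y|$ and $L'=|h(x)-h(y)|$. Suppose that
\begin{equation}\label{eq:kernel}
\Phi(L')\le\alpha\,\Phi(L)\ \text{ for }L\le1,\qquad \Phi(L')\le\beta(L)\ \text{ for }L\ge1,
\end{equation}
where $\beta$ is decreasing. Let $\nu$ have finite energy, and let $\nu_j=\nu([j,j+1))$. For every integer $l\ge1$,
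\[
(\nu\otimes\nu)\{l\le|x-y|<l+1\}\le4\sum_j\nu_j^2\le C\cE_I(\nu).
\]
By \eqref{eq:green}, we conclude that
\begin{equation}\label{eq:schur}
\cE_{\psi(I)}(\psi_*\nu)\le C\Bigl(\alpha+\sum_{l\ge1}\beta(l)\Bigr)\cE_I(\nu).
\end{equation}

Since $m(L')\ge m(L)/Q$, the estimates \eqref{eq:mL} give \eqref{eq:kernel} with $\alpha=CQ$ and $\beta(L)=CQL^{-1}e^{-cL/Q}$. Now \eqref{eq:schur} proves the first bound.

For the second bound, let $A,B$ be disjoint arcs. In the strip model of $A$, we see that $B$ can be cut into at most $C(1+m(A,B))$ arcs $B_j$ with $m(A,B_j)\le1$. By subadditivity,
\[
m(\psi(A),\psi(B))\le C\rho\,(1+m(A,B)).
\]
We apply this to the complementary arcs, using \eqref{eq:conj}, and also to $\psi^{-1}$. This gives
\[
1/m(L')\le C\rho\,(1+1/m(L)),\qquad m(L)\le C\rho\,(1+m(L')).
\]
By \eqref{eq:mL}, \eqref{eq:kernel} now holds with $\alpha=C\rho$ and $\beta(L)=C\rho\, e^{-cL/\rho}$. Then \eqref{eq:schur} proves the second bound.
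\end{proof}

\subsection{Proof of Theorem~\ref{thm:quad}}
The two upper bounds follow from Proposition~\ref{prop:key} and Lemmas~\ref{lem:P} and~\ref{lem:Q}. For $N=2^n$ large, we now construct $\vp$ with
\begin{equation}\label{eq:example}
Q(\vp)\le CN,\qquad G(\vp)\ge cN\log N .
\end{equation}
By \eqref{eq:GC} and the upper bound just proved, this forces $Q(\vp)\asymp N$ and completes the proof.

Let $p$ be the function on $\m R$ which is linear between integers and satisfies $p(k)=N/\gcd(k,N)$ for $k\in\m Z$. It is $N$-periodic and takes values in $[1,N]$. It equals $N$ at odd integers, and its slopes lie between $N/2$ and $N$ in absolute value. Define
\[
h(x)=\int_0^xNe^{-p(t)}\,\dd t .
\]
Let $\vp$ act by $h$ on both edges of the strip $\Sigma$, which we identify conformally with $\m D$. It is quasisymmetric, because $(x,y)\mapsto(h(x),y)$ is a bi-Lipschitz extension. Below, $|A|$ is the length of an interval $A$, $\hat A=\min(|A|,1)$, and $p_A=\min_Ap$.

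\begin{lemma}\label{lem:h}
If $|A|\le N$, then $|h(A)|\asymp\min(1,N|A|)\,e^{-p_A}$. If $|A|\ge N$, then $|h(A)|\asymp|A|/N$. If $1\le|A|\le N$, then $p_A\le2N/|A|$.
\end{lemma}

\begin{proof}
The last claim holds because $A$ contains a multiple of the largest power of two not exceeding $|A|$. The second claim follows from the first by periodicity.

For the first claim, note that $p\le p_A+1$ on a subinterval of length $\min(|A|,1/N)$. This gives the lower bound. The bound $|h(A)|\le N|A|e^{-p_A}$ is clear. Integrating between consecutive integers, we also get
\[
|h(A)|\le4e^{-p_A}+4\sum_{k\in A\cap\m Z}e^{-p(k)} .
\]
If $A$ contains integers, let $2^i\ge p_A$ be the least value of $p$ on them. The integers with $p(k)\le2^j$ are the multiples of $N/2^j$. Hence $|A|\le 2N/2^i$, and for $i\le j\le n$ at most $3\cdot2^{j-i}$ integers in $A$ have $p(k)=2^j$. So the sum is at most $Ce^{-2^i}\le Ce^{-p_A}$.
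\end{proof}

\emph{The lower bound in \eqref{eq:example}.} Let $I$ be the lower edge. On the upper edge, let $\nu$ be normalized Lebesgue measure on the union of the intervals $[k-\frac12,k+\frac12]$ with $k$ odd and $0<k<N$. Since $\Phi$ is integrable, $\cE_I(\nu)\le C/N$.

For $0\le j<n$, consider the $2^j$ intervals
\[
[\,lN2^{-j}+\tfrac12,\ (l+1)N2^{-j}-\tfrac12\,],\qquad 0\le l<2^j.
\]
Each has $\nu$-mass $2^{-j}$, and $p\ge2^j$ on it. By Lemma~\ref{lem:h}, its image has length at most $Ce^{-2^j}$. As $\Phi(L)\ge\log(1/L)$, we have $\Phi(|h(x)-h(y)|)\ge2^j-C$ on a set of $\nu\otimes\nu$-measure at least $2^{-j}$. Summing over $j$ gives $\cE_I(h_*\nu)\ge cn$ for large $n$. Hence $G(\vp)\ge cNn$.

\emph{The upper bound in \eqref{eq:example}.} Let $A,B$ be disjoint arcs, and write $m=m(A,B)$ and $m'=m(\vp(A),\vp(B))$. We must show that $m\le CNm'$. Every arc consists of at most three intervals on the edges, up to the two ends of $\Sigma$. By subadditivity, monotonicity and a limit, we may assume that $A$ and $B$ are bounded intervals.

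We transfer \eqref{eq:cr} to $\Sigma$ by the map $e^{2z}$. If $A$ and $B$ lie on the same edge and $U$ is the interval between them, then
\[
\chi=\frac{\sinh|A|\,\sinh|B|}{\sinh|U|\,\sinh(|A|+|U|+|B|)},
\]
and therefore
\begin{equation}\label{eq:same}
m\asymp\vartheta\bigl(\log(r/\hat U)-|U|\bigr),\qquad r=\min(\hat A,\hat B).
\end{equation}
If $A=[a_1,a_2]$ and $B=[b_1,b_2]$ lie on opposite edges, then
\[
\chi=\frac{\sinh|A|\,\sinh|B|}{\cosh(a_1-b_1)\,\cosh(a_2-b_2)},
\]
and therefore
\begin{equation}\label{eq:opp}
m\asymp\vartheta\bigl(2s+\log(\hat A\hat B)\bigr),\qquad s=\min(a_2,b_2)-\max(a_1,b_1).
\end{equation}
The same formulas apply to $m'$. There are three cases.

\emph{Case 1: the same edge and $|U|\ge r$, or opposite edges and $s\le1$.} Then $1/m$ is comparable to
\[
1+|U|+\log(\hat U/r)\qquad\text{or}\qquad 1+\max(-s,0)+\log\bigl(1/(\hat A\hat B)\bigr),
\]
respectively. We have $e^{-N}\le h'\le N$, and $|h(J)|\le C(1+|J|)$ for every interval $J$. So applying $h$ increases each of these expressions by a factor at most $CN$. Hence $1/m'\le CN/m$.

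\emph{Case 2: the same edge and $|U|<r$.} Now $m\asymp1+\log(r/|U|)$. The subintervals of $A$ and $B$ of length $r$ adjacent to $U$ both contain a point where $p\le p_U+N|U|$. By Lemma~\ref{lem:h} and \eqref{eq:same},
\[
m'\ge c\,\vartheta\Bigl(\log\frac{\min(1,Nr)}{\min(1,N|U|)}-N|U|\Bigr).
\]
If $|U|\ge1/N$, this gives $m'\ge c/(N|U|)$. Moreover $m\le C\log(e/|U|)\le C$ when $|U|\ge\frac12$, and in general $m\,|U|\le C|U|\log(e/|U|)\le C$. Hence $m/m'\le CN\,m|U|\le CN$. If $|U|<1/N$, the logarithm in the display is at least $\max\bigl(0,\log(r/|U|)-\log N\bigr)$, and so $m\le Cm'\log N$.

\emph{Case 3: opposite edges and $s\ge1$.} Here $m\asymp s$. The interval $J=[a_1,a_2]\cap[b_1,b_2]$ has length $s$. By Lemma~\ref{lem:h}, $|h(J)|\ge ce^{-2N/s}$ if $s\le N$, and $|h(J)|\ge cs/N$ if $s\ge N$. In both situations \eqref{eq:opp} gives $m'\ge cs/N$.

This proves \eqref{eq:example} and Theorem~\ref{thm:quad}. \qed

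\section{Loewner energy}\label{sect:energy}
Let $\vp\in\WP(\m S^1)$. By \cite[Theorems~1.6 and 1.10]{FVW}, there are numbers $\delta_k\in[0,1)$ such that the squared singular values of $\CC_\vp$ are $(1+\delta_k)/(1-\delta_k)$ and their reciprocals, and
\begin{equation}\label{eq:det}
I^L(\vp)=-12\sum_k\log(1-\delta_k^2).
\end{equation}
The operator $\CC_{\vp^{-1}}$ has the same singular values. The next lemma shows that one badly distorted square produces many large singular values.

\begin{lemma}\label{lem:count}
We have $\rho(\vp)\le C\bigl(1+\#\{k:\delta_k\ge\frac12\}\bigr)$.
\end{lemma}

\begin{proof}
Let $A,B$ be arcs with $m(A,B)=t$ and $m(\psi(A),\psi(B))\le1$, where $\psi\in\{\vp,\vp^{-1}\}$. By the min--max principle, it suffices to find a subspace of $\dot H^{1/2}$ of dimension at least $ct-C$ on which $\cD(u\circ\psi^{-1})\ge3\cD(u)$.

Map the source disk conformally onto $(0,t)\times(0,1)$, with $A$ as top and $B$ as bottom. Map the target disk onto the upper half-plane so that $\psi(A)=[0,1]$ and $\psi(B)$ is the complement of an interval $(-a,1+a)$. Since $m(\psi(A),\psi(B))\le1$, we have $a\ge a_0$ for an absolute constant $a_0>0$.

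Let $L=216\pi$ and $n=\lfloor t/L\rfloor$. For $0\le i<n$, let $P_i\subset[0,1]$ be the image under $\psi$ of the part of the top above $[iL,(i+1)L]$. For $1\le i\le n-2$, let $b_i$ be the function on the rectangle which depends only on $x$, is $1$ on $[iL,(i+1)L]$, is $0$ outside $((i-1)L,(i+2)L)$, and is linear on the two remaining intervals.

Call $i$ \emph{good} if $|P_i|\le a_0/2$ and $|P_i|\ge|P_{i'}|$ for some $i'=i\pm1$. The second condition holds for at least one of any two consecutive indices, and the first fails for at most $2/a_0$ indices. So some residue class modulo $3$ contains a set $\mathcal G$ of at least $n/6-C$ good indices. The sets $\{b_i\neq0\}$, $i\in\mathcal G$, are disjoint.

For $i\in\mathcal G$, let $Z_i$ be the interval of length $|P_i|$ adjacent to $P_{i'}$ on the side away from $P_i$. It is disjoint from $\psi(B)$, and $b_i\circ\psi^{-1}$ vanishes on it. Its points are within distance $3|P_i|$ of all points of $P_i$.

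Select each index of $\mathcal G$ independently with probability $1/4$. Given that $i$ is selected, the expected proportion of $Z_i$ on which some selected $b_j\circ\psi^{-1}$ is nonzero is at most $1/4$. So with conditional probability at least $1/2$, this proportion is at most $1/2$. Discard the selected indices for which this fails. For some outcome, the remaining set $\mathcal G'$ has at least $\#\mathcal G/8$ elements.

Let $u=\sum_{i\in\mathcal G'}c_ib_i$ with $c_i$ real, and let $v=u\circ\psi^{-1}$ on the boundary. Then $\cD(u)\le\frac2L\sum c_i^2$. For $i\in\mathcal G'$, we have $v=c_i$ on $P_i$ and $v=0$ on at least half of $Z_i$. By the Douglas formula,
\[
\cD(v)=\frac1{2\pi}\iint_{\m R^2}\frac{|v(x)-v(y)|^2}{|x-y|^2}\,\dd x\,\dd y\ge\frac1{36\pi}\sum_{i\in\mathcal G'}c_i^2\ge3\cD(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
By Lemma~\ref{lem:count} and \eqref{eq:det}, $\rho(\vp)\le C(1+I^L(\vp))$. Proposition~\ref{prop:key} and Lemma~\ref{lem:Q} give $K(\vp)\le C\rho(\vp)^2$, which proves the upper bound.

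For the example, let $t\ge1$. Let $\gamma$ be the smooth curve through $\infty$ that follows $\m R$ up to $t$, turns up and runs back along $[0,t]+\ii$, turns up again and runs forward along $[0,t]+2\ii$, and then returns to $\m R$ and follows it to $+\infty$. The three connecting arcs have fixed shapes, independent of $t$, and stay outside $0<x<t$.

By \cite[Theorem~1.1]{W}, $\pi I^L(\gamma)$ is the Dirichlet integral over $\m C\smallsetminus\gamma$ of $\log|H'|$, where $H$ maps the two components conformally onto the upper and lower half-planes and fixes $\infty$. This equals the Dirichlet integral of $-\arg H'$, which is the bounded harmonic extension of the tangent angle of $\gamma$. The tangent angle has a $C$-Lipschitz extension to $\m C$ that vanishes outside a rectangle of area $Ct$. By the Dirichlet principle, $I^L(\gamma)\le Ct$.

The channels $(0,t)\times(0,1)$ and $(0,t)\times(1,2)$ lie on different sides of $\gamma$. Let $u=\sin(\pi x/t)$ on the two segments $[0,t]$ and $[0,t]+\ii$, and let $u=0$ on the rest of $\gamma$. On the side containing the first channel, extend $u$ by $\sin(\pi x/t)$ in the channel and by zero elsewhere. This extension has Dirichlet integral $\pi^2/(2t)$. On the other side, integration along vertical segments of the second channel shows that every extension has Dirichlet integral at least $t/2$. Hence
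\[
K(\vp)\ge\|\CC_\vp\|^2\ge t^2/\pi^2\ge c\,I^L(\gamma)^2.
\]
By the upper bound, $I^L(\gamma)\to\infty$ as $t\to\infty$.
\end{proof}

\section{Pseudo-Anosov maps}\label{sect:pA}
In this section, constants may depend on $S$ and $T$.

\begin{proof}[Proof of Theorem~\ref{thm:pA}]
By \eqref{eq:classical} and Theorem~\ref{thm:quad}, it is enough to prove that $Q(\vp^{\circ n})\asymp\lambda^n$.

Changing the complex structure on $S$ conjugates $\vp$ by a fixed quasisymmetric map, which changes $Q(\vp^{\circ n})$ by a bounded factor. So we may assume that $T$ is the map $\xi+\ii\eta\mapsto\lambda\xi+\ii\eta/\lambda$ in the natural coordinates of a holomorphic quadratic differential on $S$. Lift the associated flat metric to $\m D$, and let $\tilde T$ be the lift of $T$ with boundary map $\vp$.

The flat metric is complete, CAT(0), and quasi-isometric to the hyperbolic metric. Any two points of $\m S^1$ are joined by a flat geodesic, and every flat geodesic line is within bounded Hausdorff distance of the hyperbolic geodesic with the same endpoints; see \cite[Chapter~III.H]{BH}. The maps $\tilde T^{\pm1}$ are $\lambda$-Lipschitz in the flat metric. They send flat geodesics to flat geodesics, because they preserve straight segments and the condition that an angle is at least $\pi$.

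Let $A,A',B,B'$ be the consecutive sides of a quadrilateral. Let $s$ be the hyperbolic distance between the geodesics spanning $A$ and $B$, and let $t$ be the corresponding distance for $A'$ and $B'$. The cross-ratio in \eqref{eq:cr} is $\chi=\sinh^2(t/2)=\sinh^{-2}(s/2)$. Therefore
\[
m(A,B)\asymp\frac{1+t}{1+s},\qquad \min(s,t)\le C .
\]
Choose flat geodesics $\gamma_A,\gamma_{A'},\gamma_B,\gamma_{B'}$ spanning the four arcs. Using flat distances, set
\[
\sigma_k=1+\operatorname{dist}(\tilde T^k\gamma_A,\tilde T^k\gamma_B),\qquad
\tau_k=1+\operatorname{dist}(\tilde T^k\gamma_{A'},\tilde T^k\gamma_{B'}).
\]
Then, with a constant $C_0$ independent of the quadrilateral and of $k$,
\begin{equation}\label{eq:st}
m_k:=m(\vp^{\circ k}(A),\vp^{\circ k}(B))\asymp\frac{\tau_k}{\sigma_k},\qquad \min(\sigma_k,\tau_k)\le C_0 .
\end{equation}
Each of the sequences $\sigma_k$ and $\tau_k$ changes by a factor at most $\lambda$ in one step.

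We claim that $\tau_n\sigma_0/(\sigma_n\tau_0)\le C\lambda^n$. This is clear if $\sigma_0\le C_0$ or $\tau_n\le C_0$. Otherwise $\tau_0\le C_0<\tau_n$, and we let $k$ be the first index with $\tau_k>C_0$. Then $\tau_k\le C_0\lambda$ and $\sigma_k\le C_0$, so
\[
\tau_n\sigma_0\le\lambda^{n-k}\tau_k\cdot\lambda^k\sigma_k\le C_0^2\lambda^{n+1}.
\]
This proves the claim. By \eqref{eq:st}, $m_n\le C\lambda^nm_0$, and hence $Q(\vp^{\circ n})\le C\lambda^n$.

For the lower bound, take a horizontal segment of length $d$ that contains no singularity and whose endpoints lie on nonsingular vertical leaves $\gamma_A$ and $\gamma_B$. It is a common perpendicular of these two geodesics, so it realizes their distance. For fixed large $d$, the two leaves therefore span disjoint closed arcs $A$ and $B$. The same reasoning applies to their images, so $\sigma_n=1+\lambda^nd$. By \eqref{eq:st}, $m_n\le C\lambda^{-n}$, while $m_0>0$ is fixed. Thus $Q(\vp^{\circ n})\ge c\lambda^n$.
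\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ahl} L.~V. Ahlfors. Remarks on the Neumann--Poincar\'e integral equation. \emph{Pacific J. Math.} 2, 1952.

\bibitem{AH} J.~M. Anderson and A.~Hinkkanen. Quadrilaterals and extremal quasiconformal extensions. \emph{Comment. Math. Helv.} 70, 1995.

\bibitem{BA} A.~Beurling and L.~Ahlfors. The boundary correspondence under quasiconformal mappings. \emph{Acta Math.} 96, 1956.

\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{FVW} S.~Fan, F.~Viklund, and Y.~Wang. On the Loewner energy of a welding homeomorphism. arXiv:2604.16737, 2026.

\bibitem{FM} B.~Farb and D.~Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.

\bibitem{Gy} A.~Gy\'arf\'as. On the chromatic number of multiple interval graphs and overlap graphs. \emph{Discrete Math.} 55, 1985.

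\bibitem{Ker} S.~P. Kerckhoff. The asymptotic geometry of Teichm\"uller space. \emph{Topology} 19, 1980.

\bibitem{Kru} S.~L. Krushkal. Quasiconformal extensions and reflections. In \emph{Handbook of Complex Analysis: Geometric Function Theory}, Vol.~2. Elsevier, 2005.

\bibitem{Ku71} R.~K\"uhnau. Verzerrungss\"atze und Koeffizientenbedingungen vom Grunskyschen Typ f\"ur quasikonforme Abbildungen. \emph{Math. Nachr.} 48, 1971.

\bibitem{Ku82} R.~K\"uhnau. Quasikonforme Fortsetzbarkeit, Fredholmsche Eigenwerte und Grunskysche Koeffizientenbedingungen. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 7, 1982.

\bibitem{Ku86} R.~K\"uhnau. Wann sind die Grunskyschen Koeffizientenbedingungen hinreichend f\"ur $Q$-quasikonforme Fortsetzbarkeit? \emph{Comment. Math. Helv.} 61, 1986.

\bibitem{Ku00} R.~K\"uhnau. Drei Funktionale eines Quasikreises. \emph{Ann. Acad. Sci. Fenn. Math.} 25, 2000.

\bibitem{McM} C.~McMullen. Amenability, Poincar\'e series and quasiconformal maps. \emph{Invent. Math.} 97, 1989.

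\bibitem{NS} S.~Nag and D.~Sullivan. Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle. \emph{Osaka J. Math.} 32, 1995.

\bibitem{Pom} Ch.~Pommerenke. \emph{Univalent Functions}. Vandenhoeck \& Ruprecht, 1975.

\bibitem{RW} S.~Rohde and Y.~Wang. The Loewner energy of loops and regularity of driving functions. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{Sch} M.~Schiffer. Fredholm eigenvalues and Grunsky matrices. \emph{Ann. Polon. Math.} 39, 1981.

\bibitem{Ste} D.~A. Stegenga. Multipliers of the Dirichlet space. \emph{Illinois J. Math.} 24, 1980.

\bibitem{Str84} K.~Strebel. \emph{Quadratic Differentials}. Springer, 1984.

\bibitem{Str99} K.~Strebel. On the dilatation of extremal quasiconformal mappings of polygons. \emph{Comment. Math. Helv.} 74, 1999.

\bibitem{Suri} S.~Suri. On some link distance problems in a simple polygon. \emph{IEEE Trans. Robot. Automat.} 6, 1990.

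\bibitem{TT} L.~A. Takhtajan and L.-P. Teo. Weil--Petersson metric on the universal Teichm\"uller space. \emph{Mem. Amer. Math. Soc.} 183, 2006.

\bibitem{W} Y.~Wang. Equivalent descriptions of the Loewner energy. \emph{Invent. Math.} 218, 2019.

\end{thebibliography}

\end{document}
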